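\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\SL}{{\rm SL}}

\begin{document}

\title{Thin orbits and square-root level of distribution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The values of a binary form on an orbit of a thin subgroup of $\SL_2(\Bbb{Z})$ are shown to be well distributed on average over an arbitrary set of moduli, provided that the number of moduli is slightly less than the square root of the number of group elements considered. This holds for every critical exponent and regardless of the size of the spectral gap. As applications, almost prime values are obtained, as well as asymptotic formulae for divisor sums and for power-free values.
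\end{abstract}

\maketitle

\section{Introduction}

\subsection{Almost primes}
The affine sieve of Bourgain, Gamburd and Sarnak \cite{BGS1, BGS2} produces almost primes on orbits of thin groups in great generality. The number of prime factors, however, is governed by a spectral gap, and good numerical values of this gap are known only for groups that are not very thin. The standard test case is the hypotenuse in a thin orbit of Pythagorean triples, that is, the form $x^2+y^2$ evaluated at the bottom rows of a group $\Gamma \leq \SL_2(\Bbb{Z})$. If the critical exponent $\delta$ of $\Gamma$ is close to $1$, Kontorovich and Oh \cite{KO} obtained $13$ prime factors. Bourgain and Kontorovich \cite{BK1} reduced this to $4$ for $\delta > 1-10^{-17}$, and Ehrman \cite{Eh} relaxed the last condition to $\delta>0.984$. We treat all forms and all critical exponents.

Throughout the paper, $\Gamma \leq \SL_2(\Bbb{Z})$ is finitely generated, torsion-free and non-elementary. We write $\Gamma_T = \{\gamma \in \Gamma : \|\gamma\| \leq T\}$ for the ball in the Frobenius norm, so that $|\Gamma_T| \asymp T^{2\delta}$. We fix a primitive row vector $v \in \Bbb{Z}^2$ and an integral binary form $F$ of degree $d \geq 1$ without repeated factors.

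\begin{theorem}\label{thm1}
Let $F$ be irreducible over $\Bbb{Q}$, and let $r \geq 2$ be an integer with
$$\frac{d}{\delta} < \Lambda_r := r+1-\frac{\log(4/(1+3^{-r}))}{\log 3}.$$
Then there is $q_1 \in \Bbb{N}$ such that, for large $T$, there are $\gg T^{2\delta}/\log T$ elements $\gamma \in \Gamma_T$ for which $F(v\gamma)$ has at most $r$ prime factors not dividing $q_1$, counted with multiplicity. If $\delta>1/2$ and every positive integer is coprime to some value $F(v\gamma)$, one can take $q_1=1$.
\end{theorem}

Note that $\Lambda_r > r-2/7$. In particular, the hypotenuse has infinitely often at most \emph{three} prime factors if $\delta>0.722$, and at most four if $\delta>0.534$.

\subsection{Level of distribution}
Results of this kind depend on how far the number of $\gamma \in \Gamma_T$ with $q \mid F(v\gamma)$ can be evaluated on average over $q \leq Q$; see \cite{Ko} for a survey of this problem. Suppose that the congruence covers of $\Gamma \backslash \Bbb{H}$ have no spectrum below $\theta(1-\theta)$ apart from the base eigenvalue, where $1/2 \leq \theta < \delta$. Then one can take $Q = T^{2(\delta-\theta)-\varepsilon}$, cf.\ \cite{HK}. With Gamburd's \cite{Ga} value $5/6$ for the new spectrum this stays below $T^{1/3}$. For the hypotenuse, the level $T^{7/12-\varepsilon}$ was reached in \cite{BK1}, for a specially weighted sequence. That argument replaces the orbit by all of $\Bbb{Z}^2$ after Cauchy's inequality, and therefore requires $\delta$ to be close to $1$.

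We obtain the level
$$Q = T^{\delta-\varepsilon}$$
for the full ball and for every $\delta>0$. For $\delta<1$ this exceeds the level $T^{2\delta-1-\varepsilon}$ that the best conceivable gap $\theta=1/2$ would give. Expansion is still used, but it only has to save an arbitrarily small power of $T$.

Three ideas are borrowed from earlier work. The use of multilinear structure in thin groups is due to Bourgain and Kontorovich \cite{BK1, BK2}. For the groups $\Gamma_0(q)$, Grimmelt and Merikoski \cite{GM1, GM2} combine a spectral gap with Cauchy's inequality and a divisor bound on average over the level, and our final estimate is a combinatorial analogue of this. Finally, operator norms are bounded by the multiplicity argument of Sarnak and Xue \cite{SX}, which was brought to thin groups in \cite{Ga, BGS2, MOW}.

\subsection{Statement of the distribution theorem}
Let $G_q$ be the image of $\Gamma$ in $\SL_2(\Bbb{Z}/q\Bbb{Z})$ and let $\Gamma(q)$ be the kernel. By strong approximation \cite{We}, the closure of $\Gamma$ in $\SL_2(\widehat{\Bbb{Z}})$ is open. Thus $G_q$ has bounded index, and there is $q_0 \in \Bbb{N}$ such that
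\begin{equation}\label{strong}
G_{qm} = G_q \times \SL_2(\Bbb{Z}/m\Bbb{Z}) \quad \text{if } (m,q_0q)=1.
\end{equation}
If $\delta>1/2$, every $q \in \Bbb{N}$ is called \emph{admissible}. If $\delta \leq 1/2$, we enlarge $q_0$ as required in Lemma \ref{count} below, and call $q$ admissible if $(q,q_0)=1$. Put
$$g(q) = |G_q|^{-1}\,\#\{\xi \in G_q : F(v\xi) \equiv 0 \ (\text{mod } q)\}.$$

\begin{theorem}\label{thm2}
For every $\varepsilon>0$ there is $\eta>0$ with the following property. If $T \geq 2$ and $\mathcal{Q}$ is any set of at most $T^{\delta-\varepsilon}$ admissible moduli, then
$$\sum_{q \in \mathcal{Q}} \Bigl| \#\{\gamma \in \Gamma_T : F(v\gamma) \neq 0,\ q \mid F(v\gamma)\} - g(q)|\Gamma_T| \Bigr| \ll T^{2\delta-\eta}.$$
More generally, let $m$ be coprime to $q_0$ and to all $q \in \mathcal{Q}$, and let $\xi \in G_m$. If one adds the condition $\gamma \equiv \xi \ ({\rm mod}\ m)$ and divides the main term by $|G_m|$, the sum is $\ll m^{C'}T^{2\delta-\eta}$, where $C'$ depends only on $\Gamma$.
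\end{theorem}

We do not compute $\eta$, which depends on the spectral gap. For linear forms, the level $T^{\delta-\varepsilon}$ passes the square root of the values as soon as $\delta>1/2$, and this solves the divisor problem on such orbits. Let $\tau_k$ denote the $k$-fold divisor function.

\begin{theorem}\label{thm3}
Let $k \geq 2$ and $\delta>1-1/k$, and let $F(x)=xy$ for a primitive column vector $y \in \Bbb{Z}^2$. Then
$$\sum_{\substack{\gamma \in \Gamma_T \\ v\gamma y \neq 0}} \tau_k(|v\gamma y|) \sim \mathfrak{c}_k\, |\Gamma_T| \frac{(\log T)^{k-1}}{(k-1)!},$$
where
$$\mathfrak{c}_k = \prod_{p \mid q_0}\Bigl(1-\frac1p\Bigr)^{k-1} \sum_{q \mid q_0^{\infty}} \tau_{k-1}(q)g(q) \prod_{p \nmid q_0} \frac{p+(1-1/p)^{k-1}}{p+1} > 0.$$
\end{theorem}

Theorem \ref{thm2} restricts only the number of moduli, not their size. This makes it well suited to power-free values. These were studied for orbits of arithmetic groups in \cite{BG}, and for discriminants in semigroups with $\delta$ close to $1$ in \cite{BK2}.

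\begin{theorem}\label{thm4}
Let $k \geq 2$ and $\delta>d/(k+1)$. Then the proportion of $\gamma \in \Gamma_T$ for which $F(v\gamma)$ is $k$-free tends to
$$\mathfrak{s}_0 \prod_{p \nmid q_0} (1-g(p^k)),$$
where $\mathfrak{s}_0$ is the proportion of $\xi \in G_{q_0^k}$ such that $p^k \nmid F(v\xi)$ for all $p \mid q_0$. The limit is positive if at least one value $F(v\gamma)$ is $k$-free.
\end{theorem}

For instance, hypotenuses are squarefree with the expected density whenever $\delta>2/3$.

\subsection{Heuristics}
We sketch the proof of Theorem \ref{thm2} for prime moduli $q \asymp Q$. Pretend that $\Gamma_T$ is a product $AMB$, where $|A|$ and $|B|$ are about $Q$ and the middle factor $M$ is short. Let $\alpha_q$ be the distribution of the points $va$, $a \in A$, on $\Bbb{P}^1(\Bbb{Z}/q\Bbb{Z})$, and let $\beta_q$ be that of the zeros of the forms $x \mapsto F(xb)$, $b \in B$. By expansion, the error term for the modulus $q$ should be at most
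$$|M|^{1-c}\,\|\alpha_q\|_2\|\beta_q\|_2$$
for some $c>0$. We know little about an individual norm $\|\alpha_q\|_2$. However, two points collide modulo $q$ only if $q$ divides their determinant, and two forms share a zero only if $q$ divides their resultant. Hence $\sum_q (\|\alpha_q\|_2^2+\|\beta_q\|_2^2)$ is at most about $Q^2$. The total error is therefore about $|\Gamma_T|\,|M|^{-c}$, which is acceptable however small $c$ may be.

The work consists in cutting the ball into such products, also in the presence of cusps, and in proving expansion for the irregular sets $M$ that arise.

\subsection{Notation}
We write $|\cdot|$ for the Euclidean norm of a vector and for the operator norm of a matrix, and $w^{\top}$ for the transpose. As usual, $\omega(q)$ is the number of distinct prime factors of $q$. Implied constants may depend on $\Gamma, v, y, F, k, r$ and $\varepsilon$. The notation $X \preccurlyeq Y$ means that $X \ll_{\nu} T^{\nu}Y$ for every $\nu>0$.

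\section{Counting in congruence classes}

All the spectral information that we need is contained in the following known result.

\begin{lemma}\label{count}
There are $c_{\Gamma}, C, \eta_0>0$ such that
\begin{equation}\label{counteq}
\#\{\gamma \in \Gamma_T : \gamma \equiv \xi \ ({\rm mod}\ q)\} = \frac{c_{\Gamma}T^{2\delta}}{|G_q|} + O(q^CT^{2\delta-\eta_0})
\end{equation}
for all $T \geq 1$, all admissible $q$ and all $\xi \in G_q$. Moreover, $\Gamma_T$ becomes equidistributed in $G_q$ for every fixed $q \in \Bbb{N}$.
\end{lemma}

\textbf{Proof.} If $\Gamma$ contains a parabolic element, then $\delta>1/2$ by \cite{Be}. Thus for $\delta \leq 1/2$ the group is convex cocompact, and hence a classical Schottky group \cite{Bu}. In this case \eqref{counteq} is the main theorem of \cite{MOW}, in the form given in Section 3 of that paper.

Let $\delta>1/2$. By \cite[Theorem 1]{BV}, the Cayley graphs of all the groups $G_q$ form a family of expanders. By \cite[Theorem 1.2]{BGS2}, there is therefore $1/2<\theta<\delta$ such that, apart from the simple eigenvalue $\delta(1-\delta)$, the spectrum of $\Gamma(q)\backslash \Bbb{H}$ lies in $[\theta(1-\theta),\infty)$ for all $q$.

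Now \eqref{counteq} follows by the usual smoothing. Lift $\xi$ to $\Gamma$. Let $\Psi, \Psi'$ be the projections to $\Gamma(q)\backslash\Bbb{H}$ of the $L^1$-normalized characteristic functions of the balls of small radius $\varrho$ about $i$ and $\xi i$. Let $\mathcal{K}_t$ be the operator that integrates over balls of radius $t$. Then $\langle \mathcal{K}_t\Psi,\Psi'\rangle$ lies between the numbers of $\gamma \in \Gamma(q)\xi$ with ${\rm dist}(i,\gamma i) \leq t-2\varrho$ and with ${\rm dist}(i,\gamma i) \leq t+2\varrho$. The normalized base eigenfunction for $\Gamma(q)$ is $|G_q|^{-1/2}$ times that for $\Gamma$, so the spectral theorem gives
$$\langle \mathcal{K}_t\Psi,\Psi'\rangle = c\,|G_q|^{-1}e^{\delta t}(1+O(\varrho)) + O(\varrho^{-2}e^{\theta t})$$
with $c>0$ independent of $q$ and $\xi$. We choose $\varrho \asymp e^{(\theta-\delta)t/3}$ and recall that $\|\gamma\|^2 = 2\cosh {\rm dist}(i,\gamma i)$.

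Finally, let $q$ be fixed. By \cite[Th\'eor\`eme 4.1.1]{Ro}, the number of $\gamma \in \Gamma(q)$ with ${\rm dist}(z,\gamma z') \leq t$ is asymptotic to a constant multiple of $\|\mu_z\|\,\|\mu_{z'}\|e^{\delta t}$, where $(\mu_z)$ is the Patterson density of $\Gamma(q)$. This is also the Patterson density of $\Gamma$, so $\|\mu_{\xi i}\|$ does not depend on $\xi \in \Gamma$. This proves the last assertion. \\

We may assume that $\eta_0<\delta$, and that $\eta_0 \leq 2\delta-1$ if $\delta>1/2$. The form $F$ has finitely many primitive zeros, and the stabilizer of $v$ in $\Gamma$ is trivial or generated by a parabolic element. Hence $F(v\gamma)=0$ has $O(1)$ or $O(T)$ solutions $\gamma \in \Gamma_T$, respectively. In either case
\begin{equation}\label{zeros}
\#\{\gamma \in \Gamma_T : F(v\gamma)=0\} \ll T^{2\delta-\eta_0}.
\end{equation}

\section{Combinatorial lemmas}

Let
$$L = \begin{pmatrix} 1&0\\1&1 \end{pmatrix}, \quad R = \begin{pmatrix} 1&1\\0&1 \end{pmatrix}, \quad S = \begin{pmatrix} 0&-1\\1&0 \end{pmatrix}.$$
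A \emph{word} is a possibly empty product of the letters $L$ and $R$, and a \emph{run} is a maximal block of equal letters. The group ${\rm PSL}_2(\Bbb{Z})$ is the free product of the groups generated by $S$ and by $SR = \pm(SL)^{-1}$. Hence every $\gamma \in \Gamma \setminus \{I\}$ has a unique representation
\begin{equation}\label{normal}
\gamma = \sigma w \sigma', \quad \sigma \in \{\pm I, \pm S\}, \quad \sigma' \in \{I,S\},
\end{equation}
with a non-empty word $w$, and $\|\gamma\|=\|w\|$.

Words $x,y$ satisfy $\max(\|x\|,\|y\|) \leq \|xy\| \leq \|x\|\|y\|$, and attaching a letter at most doubles the norm. Transposition reverses a word and interchanges the two letters, and
\begin{equation}\label{inverse}
w^{-1} = Sw^{\top}S^{-1}.
\end{equation}
Let $\mathcal{W}$ be the set of all blocks of consecutive letters in the words \eqref{normal}, including the empty block. For $K \geq 1$, let $\mathcal{W}_K \subseteq \mathcal{W}$ consist of the words whose runs all have length at most $K$.

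\begin{lemma}\label{words}
There is a finite set $\mathcal{E} \subseteq \SL_2(\Bbb{Z})$ such that $\sigma w' \in \Gamma\mathcal{E}$ for every representation \eqref{normal} and every prefix $w'$ of $w$. For $T \geq 2$ and $K \geq 1$ we have
\begin{equation}\label{wordcount}
\#\{w \in \mathcal{W} : \|w\| \leq T\} \ll T^{2\delta}
\end{equation}
and
\begin{equation}\label{longruns}
\#\{w \in \mathcal{W}\setminus\mathcal{W}_K : \|w\| \leq T\} \ll T^{2\delta}K^{-\eta_0}\log T.
\end{equation}
\end{lemma}

\textbf{Proof.} Identify ${\rm PSL}_2(\Bbb{Z})$ with the set of edges of its Bass--Serre tree. If $w'$ is non-empty, then $\sigma w'$ lies on the geodesic from $I$ to $\gamma$. Let $\mathcal{E}$ consist of $\pm I, \pm S$ and the lifts of the edges on the geodesics from $I$ to a finite set of generators of $\Gamma$. Then $\Gamma\mathcal{E}$ is connected and contains $\Gamma$, so it contains the geodesic from $I$ to every $\gamma \in \Gamma$. This proves the first assertion. It follows that $\mathcal{W} \subseteq \mathcal{E}^{-1}\Gamma\mathcal{E}$, which gives \eqref{wordcount}.

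If some run has length at least $|\mathcal{E}|$, then two prefixes that differ by a power of one letter give the same coset $\Gamma\sigma w'$, and so $\Gamma$ contains a parabolic element. In proving \eqref{longruns} we may therefore assume $\delta>1/2$. Let $w=xR^ky$, where $R^k$ is a run; the case of $L$ is symmetric. The word $x$ is empty or ends in $L$, so its first column has length at least $\|x\|/\sqrt2$. Similarly, the second row of $y$ has length at least $\|y\|/\sqrt2$. Hence $\|w\| \geq k\|x\|\|y\|/2$. By \eqref{wordcount} there are $\ll (T/k)^{2\delta}\log T$ pairs $(x,y)$, and we sum over $k>K$. \\

The next lemma says that words without long runs are far from degenerate.

\begin{lemma}\label{short}
Let $K \geq 1$, and let $w$ range over words whose runs have length at most $K$.

{\rm (a)} Both rows of $w$ have length at least $\|w\|/(K+2)$, and $\|xw\| \geq \|x\|\|w\|/(K+2)$ for every word $x$.

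{\rm (b)} If $x \in \Bbb{Z}^2$ is a primitive row vector, then $|xw| \gg_x \|w\|/K$.

{\rm (c)} Let $\vartheta, \vartheta' \in \Bbb{P}^1(\Bbb{C})$ and $T \geq 2$. The number of $w$ with $\|w\| \leq T$ and $\vartheta w=\vartheta'$ is $O_{\vartheta}(K+\log T)$.
\end{lemma}

\textbf{Proof.} (a) The empty word is trivial. By symmetry let $w=R^kw'$, where $1 \leq k \leq K$ and $w'$ is empty or begins with $L$. The rows of $w'$ satisfy $|r_1| \leq |r_2|$, and the rows of $w$ are $r_1+kr_2$ and $r_2$. This gives the first claim. For the second, write $xw$ as the sum over $j=1,2$ of the $j$-th column of $x$ times the $j$-th row of $w$, and note that all entries are non-negative.

(b) Suppose that the coordinates of an integral vector have opposite signs. After multiplication by a letter, either this is no longer so, or the $\ell^1$-norm has decreased. Hence either $w$ has $O_x(1)$ letters, in which case the claim is trivial, or $w=w'w''$, where $w'$ has $O_x(1)$ letters and one of the vectors $\pm xw'$ is non-negative. In the second case $|xw|$ is at least the length of a row of $w''$, and we apply (a).

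(c) If $\vartheta$ is not rational, its stabilizer in $\SL_2(\Bbb{Z})$ is finite or, up to sign, generated by a hyperbolic element. It therefore has $O_{\vartheta}(\log T)$ elements of norm at most $T^2$, which suffices. Otherwise we represent $\vartheta,\vartheta'$ by primitive vectors $x,x'$, so that $xw=\pm x'$. Fix the sign. Two solutions differ by an integral multiple of the matrix $x^{\perp}x'$, where $x^{\perp}$ is a primitive column vector with $xx^{\perp}=0$. By (b) every solution has norm $O_x(K|x'|)$, so there are $O_x(K)$ solutions. \\

We also need to know that few words contract a given vector strongly.

\begin{lemma}\label{shadow}
For $V \geq 2$, $K \geq 1$ and every unit column vector $u \in \Bbb{R}^2$ we have
$$\sum_{\substack{w \in \mathcal{W}_K \\ \|w\| \leq V}} \bigl(|wu|^{-\delta}+|w^{-1}u|^{-\delta}\bigr) \ll K^2V^{\delta}\log V.$$
\end{lemma}

\textbf{Proof.} We shall only use \eqref{wordcount} and the fact that $\mathcal{W}$ is closed under taking prefixes and suffixes. Both properties are preserved by transposition, so by \eqref{inverse} it suffices to treat the first term. Since $V^{-1} \leq |wu| \leq V$, two dyadic decompositions reduce the claim to
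\begin{equation}\label{shadoweq}
\#\{w \in \mathcal{W}_K : V/2<\|w\| \leq V,\ |wu| \leq sV\} \ll K^2V^{2\delta}s^{\delta}
\end{equation}
for $V^{-2} \leq s \leq 1$. By \eqref{wordcount} we may assume $s<1/16$.

Put $Y=s^{-1/2}/2$, so that $2<Y \leq V/2$. Write $w=xy$, where $y$ is the shortest suffix of norm at least $Y$. Then $\|y\| \leq 2Y$. As $\det y=1$, the cone spanned by the rows of $y$ has angle at least $2/\|y\|^2 \geq 2s$. None of the words $y$ arising in this way is a suffix of another, and the cones of $L$ and $R$ divide the positive quadrant in two. Hence the cones of distinct $y$ have disjoint interiors.

The longer row of $w$ lies in the cone of $y$, and it makes an angle $O(s)$ with the line orthogonal to $u$. So there are only $O(1)$ possibilities for $y$. By Lemma \ref{short}a we have $\|x\| \ll KV/Y$, and \eqref{shadoweq} follows from \eqref{wordcount}.

\section{The projective line}

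\subsection{Old and new functions}
Let $P_q=\Bbb{P}^1(\Bbb{Z}/q\Bbb{Z})$, and let $Z_q \subseteq P_q$ be the set of zeros of $F$. Since $F$ has no repeated factors, Hensel's lemma and the bounded index of $G_q$ give
\begin{equation}\label{Zq}
|Z_q| \ll d^{\omega(q)}, \quad g(q) \ll d^{\omega(q)}/q.
\end{equation}
We equip $P_q$ with the counting measure. Then $\SL_2(\Bbb{Z})$ acts unitarily on $\ell^2(P_q)$ by $(\rho(\gamma)\phi)(x)=\phi(x\gamma)$. Let $\mathcal{H}_q$ be the invariant subspace of functions whose sums over the fibres of $P_q \rightarrow P_{q/p}$ vanish for all primes $p \mid q$.

For $f \mid q$ let $z_{q,f} \in \ell^2(P_f)$ be the average of $\mathbf{1}_{Z_q}$ over the fibres of $P_q \rightarrow P_f$. Each fibre has at least $q/f$ points, so
\begin{equation}\label{zbound}
0 \leq z_{q,f} \leq |Z_q|\frac{f}{q}\,\mathbf{1}_{Z_f}.
\end{equation}
By M\"obius inversion,
\begin{equation}\label{decomp}
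\mathbf{1}_{Z_q} = \sum_{e \mid q} u_{q,e}, \quad u_{q,e} := \sum_{f \mid e} \mu(e/f)z_{q,f}.
\end{equation}
By the Chinese remainder theorem, $u_{q,e}$ is the orthogonal projection of $z_{q,e}$ onto $\mathcal{H}_e$. The following lower bound for dimensions is classical.

\begin{lemma}\label{dim}
Every non-zero $\Gamma$-invariant subspace of $\mathcal{H}_e$ has dimension $\gg e^{1/2}$.
\end{lemma}

\textbf{Proof.} As $G_e$ has bounded index, it suffices to consider irreducible $\SL_2(\Bbb{Z})$-subrepresentations. These are tensor products of subrepresentations of the spaces $\mathcal{H}_{p^j}$ with $p^j \,\|\, e$. The conjugates of $R^{p^{j-1}}$ generate a group that is transitive on each fibre of $P_{p^j} \rightarrow P_{p^{j-1}}$. Hence $R^{p^{j-1}}$ acts non-trivially on every non-zero subrepresentation of $\mathcal{H}_{p^j}$, and $R$ has there a primitive $p^j$-th root of unity as an eigenvalue. Since $R$ is conjugate modulo $p^j$ to $R^{a^2}$ for every unit $a$, it has at least $p^j/8$ distinct eigenvalues. The dimension is therefore at least $8^{-\omega(e)}e \gg e^{1/2}$.

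\subsection{Expansion for short sets}
Lemma \ref{count} concerns balls that are much larger than the modulus. We now deduce from it a power saving for arbitrarily short and rather irregular sets.

\begin{lemma}\label{mix}
There is $0<\eta_1 \leq 1$, depending only on $\Gamma$, with the following property. Let $V \geq 2$ and $J>0$, and let $M \subseteq \Gamma_V$ satisfy
$$\sum_{a \in M \cup M^{-1}} |au|^{-\delta} \leq JV^{\delta}$$
for all unit column vectors $u$. Then for every admissible $e$, the norm of the operator $X=\sum_{a \in M}\rho(a)$ on $\mathcal{H}_e$ is
$$\ll JV^{2\delta}\min(e,V)^{-\eta_1}.$$
\end{lemma}

\textbf{Proof.} Let $N_j(\gamma)$ be the number of ways of writing $\gamma$ as a product of $j$ elements of $M \cup M^{-1}$. We claim that
\begin{equation}\label{radial}
N_j(\gamma) \leq (JV^{\delta})^j|\gamma|^{-\delta}.
\end{equation}
This is clear for $j=0$. Given $\gamma$, choose unit vectors $u,u_0$ with $\gamma u_0=|\gamma|u$. Then $|a\gamma| \geq |au|\,|\gamma|$ for all $a$. Since $N_{j+1}(\gamma)=\sum_{a \in M \cup M^{-1}}N_j(a\gamma)$, the claim follows by induction.

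Let $\lambda$ be the norm in question. It is attained on some irreducible representation of $G_e$. By Lemma \ref{dim}, this representation occurs $\gg e^{1/2}$ times in the regular representation. Computing the trace of $(X^{\ast}X)^n$ in the regular representation, we obtain from \eqref{radial}
$$e^{1/2}\lambda^{2n} \ll |G_e| \sum_{\gamma \in \Gamma(e)} N_{2n}(\gamma) \leq |G_e|\,(JV^{\delta})^{2n} \sum_{\substack{\gamma \in \Gamma(e) \\ \|\gamma\| \leq V^{2n}}} |\gamma|^{-\delta}.$$
We split the last sum dyadically and apply \eqref{counteq}, recalling that $\eta_0<\delta$. This gives
$$e^{1/2}\lambda^{2n} \ll (JV^{2\delta})^{2n}\bigl(1+e^{C+3}V^{-2n\eta_0}\bigr)$$
uniformly in $n$. Let $n$ be the least positive integer with $V^{2n\eta_0} \geq e^{C+3}$. Then $\lambda \ll JV^{2\delta}e^{-1/(4n)}$. Moreover $n \ll 1+\log e/\log V$, so that $(\log e)/n \gg \min(\log e,\log V)$. The lemma follows.

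\section{The distribution theorem}

In this section we prove Theorem \ref{thm2}. We may assume that $T$ is large and $\varepsilon \leq 1/2$. For $q>T^{d+1}$ no $\gamma$ is counted, and $g(q) \ll T^{-3/2}$ by \eqref{Zq}. These moduli contribute $O(T^{2\delta-1/2})$, so we may also assume that $q \leq T^{d+1}$ for all $q \in \mathcal{Q}$. Put
\begin{equation}\label{param}
U=T^{(1-\varepsilon)/2}, \quad D=T^{\min(\varepsilon,\,\eta_0/(2C+10))}, \quad K=D^{\eta_1/20}, \quad V=(K+2)^2T^{\varepsilon}.
\end{equation}
Then $|\mathcal{Q}| \leq U^{2\delta}$ and $D \leq V$. Let
$$\Omega=\{\gamma \in \Gamma_T : \gamma \equiv \xi \ (\text{mod } m),\ F(v\gamma) \neq 0\}.$$
By \eqref{decomp}, the number to be evaluated is $\sum_{e \mid q}\sum_{\gamma \in \Omega}u_{q,e}(v\gamma)$.

\subsection{Small conductors}
Let $\bar{u}_{q,e}$ be the mean of $u_{q,e}(v\xi')$ over $\xi' \in G_e$, so that $g(q)=\sum_{e \mid q}\bar{u}_{q,e}$. For $e>D$, Lemma \ref{dim} shows that $\mathcal{H}_e$ has no non-zero $\Gamma$-invariant vector, and hence $\bar{u}_{q,e}=0$.

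By \eqref{Zq}--\eqref{decomp} we have $\|u_{q,e}\|_{\infty} \preccurlyeq e/q$. We apply \eqref{counteq} with modulus $em$, together with \eqref{strong} and \eqref{zeros}, and obtain
$$\sum_{q \in \mathcal{Q}}\sum_{\substack{e \mid q \\ e \leq D}} \Bigl|\sum_{\gamma \in \Omega}u_{q,e}(v\gamma)-\bar{u}_{q,e}\frac{|\Gamma_T|}{|G_m|}\Bigr| \preccurlyeq \sum_{e \leq D}(em)^{C+3}T^{2\delta-\eta_0} \ll m^{C+3}T^{2\delta-\eta_0/2}.$$
It remains to bound
$$\mathcal{S}(\Omega) := \sum_{q \in \mathcal{Q}}\sum_{\substack{e \mid q \\ e>D}} \Bigl|\sum_{\gamma \in \Omega}u_{q,e}(v\gamma)\Bigr|.$$

\subsection{Factorization of the ball}
If $\gamma \in \Gamma_{2T}$ and $F(v\gamma) \neq 0$, then \eqref{zbound}, \eqref{decomp} and the divisor bound give
\begin{equation}\label{pointwise}
\sum_{q \in \mathcal{Q}}\sum_{e \mid q}|u_{q,e}(v\gamma)| \preccurlyeq \sum_{f \mid F(v\gamma)}\ \sum_{\substack{q \leq T^{d+1} \\ f \mid q}}\frac{f}{q} \preccurlyeq 1.
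\end{equation}
We may therefore alter $\Omega$ by a small number of such elements.

Fix $\sigma,\sigma'$ as in \eqref{normal}. Let $\mathcal{A}$ be the set of $w_1 \in \mathcal{W}_K$ with $\sigma w_1 \in \Gamma\mathcal{E}$ and $\|w_1\| \geq U$, all of whose proper prefixes have norm less than $U$. Let $\mathcal{B}$ be the set of $w_2 \in \mathcal{W}_K$ with $w_2\sigma' \in \mathcal{E}^{-1}\Gamma$ and $\|w_2\| \geq U$, all of whose proper suffixes have norm less than $U$. These words have norm at most $2U$, so $|\mathcal{A}|,|\mathcal{B}| \ll U^{2\delta}$.

We divide $\mathcal{A}$ into classes according to
\begin{itemize}
\item the coset $\Gamma\sigma w_1$;
\item the residue of $w_1$ modulo $m$;
\item the intervals $[(1+1/K)^j,(1+1/K)^{j+1})$ containing the entries of the positive symmetric matrix $w_1^{\top}w_1$.
\end{itemize}
We divide $\mathcal{B}$ in the same way, using $w_2\sigma'\Gamma$ and $w_2w_2^{\top}$. There are $\preccurlyeq (mK)^6$ pairs of classes $(A,B)$. For any word $w_0$ we have
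$$\|w_1w_0w_2\|^2={\rm tr}\bigl((w_1^{\top}w_1)\,w_0\,(w_2w_2^{\top})\,w_0^{\top}\bigr),$$
and all entries are non-negative. Hence $\|w_1w_0w_2\|$ varies by a factor of at most $1+1/K$ as $(w_1,w_2)$ runs through $A \times B$.

Let $M=M(A,B)$ be the set of $w_0 \in \mathcal{W}_K$ with $\|w_0\| \leq V$ such that, for \emph{some} $(w_1,w_2) \in A \times B$, the matrix $\sigma w_1w_0w_2\sigma'$ lies in $\Gamma_T$ and is congruent to $\xi$ modulo $m$. By construction, \emph{all} elements of $\sigma AMB\sigma'$ then lie in $\Gamma_{(1+1/K)T}$ and are congruent to $\xi$.

Let $\Omega'$ be the union of the sets $\sigma AMB\sigma'$ over all $\sigma,\sigma',A,B$. Each $\gamma \in \Omega'$ is represented exactly once, since \eqref{normal} is unique and $w_1,w_2$ are the shortest prefix and suffix of norm at least $U$. The word of $\gamma$ has runs of length at most $3K$, so $|v\gamma| \gg U/K$ by Lemma \ref{short}b. In particular $F(v\gamma) \neq 0$.

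Conversely, let $\gamma=\sigma w\sigma' \in \Omega$ with $w \in \mathcal{W}_K$ and $\|w\|>4U^2$. The shortest prefix $w_1$ and the shortest suffix $w_2$ of norm at least $U$ cannot overlap, for otherwise $\|w\| \leq \|w_1\|\|w_2\| \leq 4U^2$. Thus $w=w_1w_0w_2$. Lemma \ref{words} shows that $w_1 \in \mathcal{A}$ and $w_2 \in \mathcal{B}$, and Lemma \ref{short}a gives $\|w_0\| \leq (K+2)^2T/U^2=V$. Hence $\gamma \in \Omega'$.

So the symmetric difference of $\Omega$ and $\Omega'$ consists of elements with $T<\|\gamma\| \leq (1+1/K)T$, elements with $\|\gamma\| \leq 4U^2$, and elements with a run longer than $K$. By \eqref{counteq}, \eqref{longruns} and \eqref{pointwise},
\begin{equation}\label{change}
|\mathcal{S}(\Omega)-\mathcal{S}(\Omega')| \preccurlyeq T^{2\delta}\bigl(K^{-\eta_0}+T^{-2\delta\varepsilon}\bigr).
\end{equation}

\subsection{The trilinear estimate}
Fix $\sigma,\sigma',A,B$. For $x \in P_e$ let
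$$\alpha_e(x)=\#\{w_1 \in A : v\sigma w_1=x \text{ in } P_e\}, \quad \beta_e(x)=\#\{w_2 \in B : xw_2\sigma' \in Z_e\}.$$
With $X=\sum_{w_0 \in M}\rho(w_0)$ we have
$$\sum_{\gamma \in \sigma AMB\sigma'}u_{q,e}(v\gamma)=\langle X\phi,\alpha_e\rangle, \quad \phi=\sum_{w_2 \in B}\rho(w_2\sigma')u_{q,e} \in \mathcal{H}_e.$$
The function $\phi$ is the orthogonal projection of $\sum_{w_2}\rho(w_2\sigma')z_{q,e}$, so \eqref{zbound} gives $\|\phi\|_2 \preccurlyeq (e/q)\|\beta_e\|_2$.

Choose $h_1,h_2 \in \mathcal{E}$ with $\sigma A \subseteq \Gamma h_1$ and $B\sigma' \subseteq h_2^{-1}\Gamma$. Then $h_1Mh_2^{-1} \subseteq \Gamma_{cV}$ for a constant $c \geq 1$. By Lemma \ref{shadow}, this set satisfies the hypothesis of Lemma \ref{mix} with $J \preccurlyeq K^2$. Since $\rho$ is unitary, the norm of $X$ on $\mathcal{H}_e$ is $\preccurlyeq K^2V^{2\delta}D^{-\eta_1}$ for all admissible $e>D$.

Let $\mathcal{D}$ be the set of divisors of elements of $\mathcal{Q}$. They are admissible, and $|\mathcal{D}| \preccurlyeq U^{2\delta}$. Summing $e/q$ over the multiples $q$ of $e$, we arrive at
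\begin{equation}\label{tri}
\mathcal{S}(\sigma AMB\sigma') \preccurlyeq K^2V^{2\delta}D^{-\eta_1}\sum_{e \in \mathcal{D}}\bigl(\|\alpha_e\|_2^2+\|\beta_e\|_2^2\bigr).
\end{equation}

Now $\|\alpha_e\|_2^2$ is the number of pairs $w_1,w_1' \in A$ for which $e$ divides $\det(v\sigma w_1,v\sigma w_1')$. By Lemma \ref{short}c, this determinant vanishes for $\preccurlyeq K|A|$ pairs. For every other pair it has $\preccurlyeq 1$ divisors. Hence
$$\sum_{e \in \mathcal{D}}\|\alpha_e\|_2^2 \preccurlyeq K|A||\mathcal{D}|+|A|^2 \preccurlyeq KU^{4\delta}.$$

Next put $F_{w_2}(x)=F(xw_2\sigma')$. Then $\|\beta_e\|_2^2$ is the sum over $w_2,w_2' \in B$ of the number of common zeros of $F_{w_2}$ and $F_{w_2'}$ in $P_e$. This number is at most $|Z_e| \preccurlyeq 1$. It vanishes unless $e$ divides the resultant of the two forms, which is an integer of size $T^{O(1)}$. The resultant is zero only if
$$\vartheta\sigma'^{-1}w_2^{-1}=\vartheta'\sigma'^{-1}w_2'^{-1}$$
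for two zeros $\vartheta,\vartheta' \in \Bbb{P}^1(\Bbb{C})$ of $F$. By \eqref{inverse} and Lemma \ref{short}c, applied to $w_2^{\top}$, this happens for $\preccurlyeq K|B|$ pairs. As before we conclude that $\sum_{e \in \mathcal{D}}\|\beta_e\|_2^2 \preccurlyeq KU^{4\delta}$.

By \eqref{param}, the right hand side of \eqref{tri} is therefore
$$\preccurlyeq K^3(VU^2)^{2\delta}D^{-\eta_1} \ll K^{-13}T^{2\delta}.$$
Summing over $\sigma,\sigma',A,B$ gives $\mathcal{S}(\Omega') \preccurlyeq m^6K^{-7}T^{2\delta}$. As $K$ is a fixed positive power of $T$, this and \eqref{change} prove Theorem \ref{thm2} with $C'=C+6$.

\section{Proof of Theorems \ref{thm3} and \ref{thm4}}

\subsection{Divisor sums}
Fix a small $\varepsilon>0$. We first show that
\begin{equation}\label{smallvalues}
\#\{\gamma \in \Gamma_T : 0<|v\gamma y| \leq T^{1-\varepsilon}\} \ll T^{2\delta-\eta}
\end{equation}
for some $\eta>0$. Let $K=T^{\varepsilon\delta/4}$. By \eqref{longruns} we need only count $\gamma=\sigma w\sigma'$ with $w \in \mathcal{W}_K$. Complete the row $v_1=v\sigma$ and the column $y_1=\sigma'y$ to matrices in $\SL_2(\Bbb{Z})$ by fixed vectors $v_2,y_2$. Then
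$$(v_1wy_1)(v_2wy_2)-(v_1wy_2)(v_2wy_1)=1.$$
Put $n=|v_1wy_1| \geq 1$. By Lemma \ref{short}b, either $n \gg \|w\|/K$ or $|v_1wy_2| \gg \|w\|/K$. In the second case the displayed identity gives $v_2wy_1 \ll Kn$. So in both cases $|wy_1| \ll Kn \leq KT^{1-\varepsilon}$. By Lemma \ref{shadow} there are $\preccurlyeq K^3T^{2\delta-\varepsilon\delta}$ such words, which proves \eqref{smallvalues}.

For $\mathbf{a} \in \Bbb{N}^{k-1}$ write $\pi(\mathbf{a})=a_1\cdots a_{k-1}$ and $h(\mathbf{a})=\pi(\mathbf{a})\max_i a_i$. Singling out the largest factor of $n$, we have
$$k\,\#\{\mathbf{a} : \pi(\mathbf{a}) \mid n,\ h(\mathbf{a})<n\} \leq \tau_k(n) \leq k\,\#\{\mathbf{a} : \pi(\mathbf{a}) \mid n,\ h(\mathbf{a}) \leq n\}.$$
In our situation $n=|v\gamma y| \leq cT$ for a constant $c$, and $h(\mathbf{a}) \leq cT$ implies $\pi(\mathbf{a}) \ll T^{1-1/k}$. Since $\delta>1-1/k \geq 1/2$, Theorem \ref{thm2} applies to all these moduli, each of which arises $\preccurlyeq 1$ times. Using \eqref{smallvalues} for the lower bound, we see that up to an error $O(T^{2\delta-\eta})$ the sum in Theorem \ref{thm3} lies between $k|\Gamma_T|\,\mathcal{G}(T^{1-\varepsilon})$ and $k|\Gamma_T|\,\mathcal{G}(cT)$, where
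$$\mathcal{G}(Y)=\sum_{h(\mathbf{a}) \leq Y}g(\pi(\mathbf{a})).$$

By \eqref{strong} we have $g(qq')=g(q)/|P_{q'}|$ for $q \mid q_0^{\infty}$ and $(q',q_0)=1$. Also $g(q) \ll 1/q$ and $|P_{p^j}|=p^{j-1}(p+1)$. Comparing Euler factors, we see that $g(\pi(\mathbf{a}))$ is the Dirichlet convolution, in $k-1$ variables, of $1/\pi(\mathbf{a})$ with an absolutely summable function of total sum $\mathfrak{c}_k$. The region
$$\{t \in \Bbb{R}_{\geq 0}^{k-1} : t_1+\ldots+t_{k-1}+\max_i t_i \leq 1\}$$
has volume $1/k!$. By dominated convergence, $\mathcal{G}(Y) \sim \mathfrak{c}_k(\log Y)^{k-1}/k!$. Theorem \ref{thm3} follows on letting $\varepsilon \rightarrow 0$.

\subsection{Power-free values}
Choose $\varepsilon>0$ with $(k+1)(\delta-\varepsilon)>d$, and put $P=T^{\delta-\varepsilon}$. Fix $z>q_0$. By the last part of Lemma \ref{count}, the proportion of $\gamma \in \Gamma_T$ with $p^k \nmid F(v\gamma)$ for all $p \leq z$ tends to
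$$\mathfrak{s}_0\prod_{p \leq z,\ p \nmid q_0}(1-g(p^k)).$$
By \eqref{zeros} we may ignore the $\gamma$ with $F(v\gamma)=0$. We apply Theorem \ref{thm2} with $\mathcal{Q}=\{p^k : z<p \leq P\}$. Together with \eqref{Zq}, it shows that these primes remove a proportion $O(1/z)+o(1)$.

It remains to show that only $o(T^{2\delta})$ elements satisfy
\begin{equation}\label{switch}
F(v\gamma)=np^k, \quad p>P, \quad n \neq 0.
\end{equation}
Here $|n| \leq P$ for large $T$. As in Hooley's work \cite{Ho}, we switch to the complementary divisor $n$ and sieve for $k$-th powers.

Let $\ell \equiv 1 \ (\text{mod } k)$ be a large prime, and let $\chi$ be a non-trivial character modulo $\ell$ with $\chi^k=1$. Then $\sum_{x \in \Bbb{F}_{\ell}^2}\chi(F(x)) \ll \ell^{3/2}$. This is obvious for $d=1$, and otherwise follows from Weil's bound for the squarefree polynomial $F(t,1)$. Hence, if $\ell \geq \ell_0$ and $\ell \nmid n$, the proportion of $\xi \in \SL_2(\Bbb{F}_{\ell})$ for which $F(v\xi)/n$ is a $k$-th power in $\Bbb{F}_{\ell}$ is $1/k+O(\ell^{-1/2}) \leq 2/3$.

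Put $\kappa=d+\omega(q_0)$ and $j=\lceil 3(\kappa+1)\log\log T\rceil$. Choose $\lceil 2\log T\rceil$ pairwise coprime integers $m$, each a product of $j$ distinct primes $\ell \equiv 1 \ (\text{mod } k)$ with $\max(\ell_0,q_0)<\ell \leq (\log T)^2$. Then $m \preccurlyeq 1$, and each $n$ in \eqref{switch} is coprime to one of them. For this $m$, the equation \eqref{switch} confines $\gamma$ to at most $(2/3)^j|G_m|$ classes modulo $m$. It also implies $n' \mid F(v\gamma)$, where $n'$ is the largest divisor of $n$ coprime to $q_0$. Each value of $n'$ arises from $O((\log T)^{\omega(q_0)})$ values of $n$.

We apply the second part of Theorem \ref{thm2} for each $m$ and each $\xi \in G_m$, with $\mathcal{Q}=\{q \leq P : (q,q_0m)=1\}$. By \eqref{Zq}, the number of $\gamma$ satisfying \eqref{switch} is
$$\ll (2/3)^jT^{2\delta}\sum_{0<|n| \leq P}g(n')+T^{2\delta-\eta/2} \ll (2/3)^j(\log T)^{\kappa}\,T^{2\delta} \ll \frac{T^{2\delta}}{\log T}.$$
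Letting $z \rightarrow \infty$, we obtain the asymptotic formula. The product converges absolutely, and none of its factors vanishes if some value $F(v\gamma)$ is $k$-free. This proves Theorem \ref{thm4}.

\section{Sieving}

We finally deduce Theorem \ref{thm1}. We use Richert's weighted sieve in the following form, see \cite[Theorem 9.3]{HR} and its proof. Consider a sequence of about $N$ positive integers, and let $\log Q \asymp \log N$. Suppose that
\begin{itemize}
\item the sequence has a multiplicative sifting density $g^{\ast}$, with $g^{\ast}(p)$ bounded away from $1$ and $\sum_{p \leq x}g^{\ast}(p)\log p=\log x+O(1)$;
\item the remainders $r_q$ satisfy $\sum_{q \leq Q}\mu^2(q)3^{\omega(q)}|r_q| \ll N(\log N)^{-2}$;
\item only $o(N/\log N)$ terms are divisible by the square of a prime in $[Q^{1/4},Q]$;
\item all terms are at most $Q^{\Lambda_r-\varepsilon}$.
\end{itemize}
Then $\gg N/\log N$ terms have at most $r$ prime factors.

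Let $q_1$ be a multiple of $q_0$, of all primes $p \leq d$, and of all primes modulo which $F$ vanishes or has a repeated factor. For each $\gamma \in \Gamma_T$ with $F(v\gamma) \neq 0$ we take the largest divisor of $F(v\gamma)$ that is coprime to $q_1$. We put $N=|\Gamma_T|$ and $Q=T^{\delta-\varepsilon}$.

By \eqref{strong} the density is multiplicative, with $g^{\ast}(p)=|Z_p|/(p+1)$ for $p \nmid q_1$ and $g^{\ast}(p)=0$ otherwise. Since $F$ is irreducible, the first condition follows from the prime ideal theorem. The second and third conditions follow from Theorem \ref{thm2}, applied to the moduli $q \leq Q$ and to the moduli $p^2$ with $Q^{1/4} \leq p \leq Q$. The fourth holds for small $\varepsilon$, because $F(v\gamma) \ll T^d$ and $d<\delta\Lambda_r$. This proves the first assertion of Theorem \ref{thm1}.

For the second assertion let $\delta>1/2$, and choose $\gamma_0 \in \Gamma$ with $(F(v\gamma_0),q_1)=1$. The group $\Gamma(q_1)$ has the same critical exponent as $\Gamma$, all moduli are admissible for it, and it satisfies \eqref{strong} with $q_1$ in place of $q_0$. The preceding argument therefore applies to $\Gamma(q_1)$ and the vector $v\gamma_0$, with the same $q_1$. All values $F(v\gamma_0\gamma)$ with $\gamma \in \Gamma(q_1)$ are coprime to $q_1$, and the proof is complete.

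\end{document}
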